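# The quantum connection, divided powers, and two-pointed stable maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum connection of a closed monotone symplectic manifold has unramified exponential type at infinity, with quasi-unipotent regularized monodromies. Pomerleano and Seidel proved this in the presence of a smooth anticanonical divisor, using wrapped Fukaya categories. Chen proved it in general, using quantum Steenrod operations. We give a short proof based on ordinary two-pointed genus zero Gromov–Witten invariants. A dimension count bounds the denominators of certain such invariants by a factorial, which makes the connection unipotent over the ring of divided power series. The rest is elementary. The argument also gives the Pomerleano–Seidel bound on Jordan blocks, with no divisor required.

## 1. Introduction

### 1.1. The quantum connection

Throughout, $M$ is a closed symplectic manifold of dimension $2n$ with $[\omega_M]=c_1(M)$. Put $H=H^*(M;\mathbb Z)/\text{torsion}$, and write small quantum multiplication by $c_1=c_1(M)$ as
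$$A=A_0+qA_1+q^2A_2+\cdots.$$
Here $A_0$ is the cup product with $c_1$, and $A_d$ is an endomorphism of $H$ of degree $2-2d$. The quantum connection is
$$\nabla=\partial_q+q^{-1}A. \tag{1.1.1}$$
Its pole at $q=0$ is simple. To look at $q=\infty$, let $\delta$ act on $H^i$ by $\lfloor i/2\rfloor$, and set $U=A|_{q=1}$. Then
$$q^{\delta}\,\nabla\, q^{-\delta}=\partial_q+U-q^{-1}\delta, \tag{1.1.2}$$
which has a pole of order at most two in the coordinate $1/q$. The singularity has *unramified exponential type* if $\nabla$ is gauge equivalent over $\mathbb C((q^{-1}))$ to
$$\bigoplus_\lambda\big(\partial_q+\lambda+q^{-1}B_\lambda\big), \tag{1.1.3}$$
with distinct $\lambda\in\mathbb C$ and constant matrices $B_\lambda$. The matrices $\exp(2\pi iB_\lambda)$, which are well defined up to conjugacy, are the *regularized formal monodromies*.

Mirror symmetry led to the conjecture that (1.1.3) always exists [KKP, GGI], and it suggests that the monodromies are quasi-unipotent. There have been two general approaches.

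- Pomerleano and Seidel [PS1, Theorem 1.2.3] proved both statements when $M$ contains a smooth anticanonical divisor with Weinstein complement. They pass through deformed symplectic cohomology and the wrapped Fukaya category, and then apply a noncommutative monodromy theorem. Their method also bounds the Jordan blocks in terms of $n$ [PS1, Theorem 1.2.4].

- Chen [C] proved both statements for all $M$. He compares the $p$-curvature of $\nabla$ with the quantum Steenrod operations of [SW], building on an idea of J. H. Lee, and concludes by Katz's theorem [K]. This approach is refined in [PS2], which records as unknown whether the bound from [PS1] holds without a divisor.

### 1.2. Results and general approach

We prove the following for every closed monotone $M$.

**Theorem 1.2.1.** *The quantum connection has unramified exponential type at $q=\infty$, and the eigenvalues of its regularized formal monodromies are roots of unity.*

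**Theorem 1.2.2.** *The Jordan blocks of those monodromies have size at most $n+1$ for the eigenvalue $1$, and at most $n$ for all other eigenvalues.*

Both follow from a statement about the other singular point, $q=0$. Consider the ring of divided power series,
$$\Gamma=\Big\{\sum_{d\ge0}a_d\,q^d/d!\;:\;a_d\in\mathbb Z\Big\}.$$

**Theorem 1.2.3.** *There is an $R\in\mathrm{End}(H)\otimes\Gamma$, with constant term the identity, such that*
$$R\,\nabla R^{-1}=\partial_q+q^{-1}N, \tag{1.2.1}$$
*where every coefficient of the power series $N$ is an endomorphism of degree $2$.*

Over $\mathbb Q[[q]]$ this is trivial, since one can solve order by order with $N=A_0$. The point is that one can get by with a single factor $d!$ in the denominators.

**Example 1.2.4.** For $\mathbb CP^1$, the series $y=\sum_e q^{2e}/(e!)^2$ lies in $\Gamma$, and (1.2.1) holds with
$$A=\begin{pmatrix}0&2q^2\\2&0\end{pmatrix},\qquad R=\begin{pmatrix}y&\frac12q\partial_qy\\0&y^{-1}\end{pmatrix},\qquad N=\begin{pmatrix}0&0\\2y^{-2}&0\end{pmatrix}.$$

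The argument has three steps.

- The space of two-pointed stable maps of Chern number $d$ carries tautological line bundles $L_1,\dots,L_d$, with Chern classes $\psi_1,\dots,\psi_d$. We define the $q^d$ coefficient of $R$ by integrating $\psi_1\cdots\psi_k$ for $k<d$. Equation (1.2.1) comes from one linear relation between divisor classes.

- The class $(k+1)!\,\psi_1\cdots\psi_k$ is the Euler class of $L_1^2\oplus L_2^3\oplus\cdots\oplus L_k^{k+1}$. With these exponents, a generic section misses all curves with automorphisms, so the resulting count is an integer.

- By (1.2.1), the first $p^2$ powers of $\nabla$ have poles of order at most $np$ at $q=0$, after reduction mod $p$. A combination of them which vanishes to higher order at infinity must therefore be zero. This gives both theorems.

Compared with [C], the divisor relation and the dimension count replace all of $\mathbb Z/p$-equivariant Gromov–Witten theory: the construction of quantum Steenrod operations, their covariant constancy and multiplicativity, and their relation to $p$-curvature. From symplectic geometry we import only the definition of genus zero invariants and their splitting and divisor properties, listed in (3.1b). Unlike [C], we use the definition by virtual classes, because multiple covers contribute to our invariants.

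Several ingredients are borrowed. The passage from nilpotence mod $p$ to regularity is due to Katz, and was applied to the formal summands of $\nabla$ by Chen. The divisor relation is that of Lee and Pandharipande [LP]. Obtaining integers by perturbing away from orbifold strata is an idea of Fukaya and Ono [FO]; see also [BX]. For descendants of a point, multiplication by a factorial is known to produce enumerative counts [T, M]. André's theory of $E$-functions [A] suggested that factorial denominators should control the singularity at infinity, but we do not use its results.

### 1.3. Conventions and notation

(a) $\mathcal O\subset\mathbb C$ denotes a ring obtained from the integers of a number field by inverting a positive integer. To *enlarge* it means to pass to a bigger ring of the same kind. We write $\mathfrak p$ for a maximal ideal, and $p$ for its residue characteristic. "Almost all" means all but finitely many.

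(b) The notation $O(q^a)$ always refers to $q=\infty$. It stands for a series with no exponents greater than $a$.

(c) Dimensions are real unless stated otherwise.

## 2. Algebraic differential equations

This section deduces Theorems 1.2.1 and 1.2.2 from Theorem 1.2.3. Section 2.1 is standard. We include the short proofs because we need the gauge transformations to be defined over $\mathcal O$.

### 2.1. Classical theory

**Lemma 2.1.1.** *Take a connection $\partial_q+U+O(q^{-1})$ with coefficients in $\mathcal O$. After enlarging $\mathcal O$, it is gauge equivalent over $\mathcal O((q^{-1}))$ to*
$$\bigoplus_\lambda(\lambda+\nabla_\lambda),\qquad \nabla_\lambda=\partial_q+U_\lambda+O(q^{-1}).$$
*Here the $\lambda$ are the distinct eigenvalues of $U$, their differences are units, and each $U_\lambda$ is nilpotent.*

*Proof.* Enlarge $\mathcal O$ so that the differences are units and $U$ can be put in Jordan form. Then $[U,\cdot]$ is invertible on off-diagonal blocks. The gauge transformation $1+q^{-k}Y$ adds $[U,Y]$ to the coefficient of $q^{-k}$, and leaves the coefficients of higher powers alone. Use this to remove the off-diagonal blocks for $k=1,2,\dots$. ∎

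In characteristic $p$, the operator $\nabla^p$ is linear over functions, by the Leibniz rule. It is called the $p$-curvature.

**Lemma 2.1.2** (Katz [K])**.** *Let $\nabla$ be a connection over $\mathcal O((q^{-1}))$ which is a nilpotent operator modulo almost all $\mathfrak p$. After enlarging $\mathcal O$, it is gauge equivalent over $\mathcal O((q^{-1}))$ to*
$$\partial_q+q^{-1}B+O(q^{-2}), \tag{2.1.1}$$
*where $B$ is in Jordan form and no two of its eigenvalues differ by a nonzero integer.*

*Proof.* Let $l$ be the rank. By the cyclic vector lemma [vdPS, Chapter 2], there is a $v$ such that $\det(v,\nabla v,\dots,\nabla^{l-1}v)\neq0$. After truncating $v$ and enlarging $\mathcal O$, we may assume that $v$ has entries in $\mathcal O[q^{\pm1}]$ and that the determinant is a unit in $\mathcal O((q^{-1}))$. Write $\nabla^lv=\sum_{i=1}^l a_i\nabla^{l-i}v$. Let $\sigma\geq-1$ be minimal such that $a_i=O(q^{i\sigma})$ for all $i$. In the basis $q^{-i\sigma}\nabla^iv$, $0\le i<l$, we have
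$$\nabla=\partial_q+q^\sigma B+(\text{lower powers of }q).$$

Suppose that $\sigma>-1$. Then $B$ is a companion matrix with nonzero last column, so it is not nilpotent modulo almost all $\mathfrak p$. Hence neither is $\nabla^p=q^{p\sigma}B^p+\cdots$. This contradicts the assumption, because nilpotence of the linear operator $\nabla^p$ is unaffected by adjoining a root of $q$ of order prime to $p$.

So $\sigma=-1$, and we have the form (2.1.1). Rescaling a generalized eigenspace of $B$ by $q$ preserves that form and shifts the corresponding eigenvalue by $1$. Finitely many such steps, and constant changes of basis, give the remaining conditions. ∎

We use two more classical facts. First, over $\mathbb C((q^{-1}))$, the condition on eigenvalues allows one to remove the term $O(q^{-2})$ from (2.1.1) by a gauge transformation [vdPS, Chapter 3]. Second, an element of $\mathcal O$ whose reduction lies in $\mathbb F_p$ for almost all $\mathfrak p$ is rational. This is Kronecker's theorem, a special case of the Chebotarev density theorem.

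### 2.2. Divided powers and poles mod $p$

We now return to the quantum connection, and assume Theorem 1.2.3. Since $R(0)=1$, the inverse $R^{-1}$ has entries in $\Gamma$. The same then holds for $N=RAR^{-1}-q(\partial_qR)R^{-1}$.

**Lemma 2.2.1.** *Let $\mathbb F$ be a field of characteristic $p$. Take $x\in H\otimes\mathbb F[q]$, and $g\in\mathbb F[t]$ of degree at most $p^2$. Then the Laurent polynomial $g(\nabla)x$ has a pole of order at most $np$ at $q=0$. In particular, if it is $O(q^{-np-1})$, then it is zero.*

*Proof.* By linearity, it suffices to consider the reduction mod $p$ of
$$\nabla^mx=R^{-1}(\partial_q+q^{-1}N)^mRx,\qquad x\in H[q],\quad m\le p^2. \tag{2.2.1}$$
Each of the $m$ factors lowers exponents by at most one. Hence the polar part of (2.2.1) is unchanged if we delete all terms $q^e$ with $e\geq p^2$ from $R$, $R^{-1}$ and $N$.

Let $v_p$ be the $p$-adic valuation. For $0\le e<p^2$ we have $v_p(e!)=\lfloor e/p\rfloor$. The truncated matrices therefore have entries in
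$$\Lambda=\Big\{\sum_ea_eq^e\in\mathbb Q[q^{\pm1}]\;:\;v_p(a_e)\geq-\lfloor e/p\rfloor\Big\}.$$
This is a ring, it is preserved by $\partial_q$, and it contains $pq^{-1}$.

Expand the $m$-th power into words in $\partial_q$ and $q^{-1}N$. Since $N$ has degree $2$, only words with at most $n$ letters $q^{-1}N$ survive. So the polar part of (2.2.1) has entries in $p^{-n}\Lambda$. For $e<-np$, its $q^e$ coefficient has valuation at least $-\lfloor e/p\rfloor-n\geq1$. ∎

Let $r$ be the rank of $H$, and $\chi\in\mathbb Z[t]$ the characteristic polynomial of $U$. The next statement is a version of what [C, PS2] obtain from Steenrod operations.

**Lemma 2.2.2.** *If $p\geq r(n+1)$, then $\chi(\nabla)^{(n+1)p}=0$ modulo $p$.*

*Proof.* Put $F_a=q^{a-\delta}H[q^{-1}]$. By (1.1.2), $\nabla$ preserves $F_a$ and acts on $F_a/F_{a-1}$ as $U$. Hence $\chi(\nabla)F_a\subset F_{a-1}$. For $x\in H\subset F_n$, this gives
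$$\chi(\nabla)^{(n+1)p}x=O(q^{n-(n+1)p}).$$
Since $p>n$, Lemma 2.2.1 shows that this vanishes mod $p$. That is enough, because mod $p$ our operator equals $\chi(\nabla^p)^{n+1}$, which is linear over functions. ∎

*Proof of Theorems 1.2.1 and 1.2.2.* Apply Lemma 2.1.1 to (1.1.2). On the $\lambda$-summand, the operators $\nabla-\mu$ for eigenvalues $\mu\ne\lambda$ are injective mod $\mathfrak p$, since they act invertibly on leading coefficients. Lemma 2.2.2 therefore implies that
$$\nabla_\lambda^{\,r(n+1)p}=0\quad\text{modulo almost all }\mathfrak p. \tag{2.2.2}$$
By Lemma 2.1.2, there is a $\Phi\in GL_r(\mathcal O((q^{-1})))$ such that
$$\Phi^{-1}\nabla\Phi=\bigoplus_\lambda\big(\partial_q+\lambda+q^{-1}B_\lambda+O(q^{-2})\big),$$
with each $B_\lambda$ as in that lemma. Over $\mathbb C$ this is equivalent to (1.1.3), which proves unramified exponential type.

It remains to study $B=B_\lambda$. Fix an integer $j\ge0$ such that $\Phi^{\pm1}=O(q^j)$. Given a constant vector $y$ in the $\lambda$-summand, let $x\in H\otimes\mathcal O[q]$ be the polynomial part of $q^j\Phi y$. Then $\Phi^{-1}x=q^jy+O(q^{j-1})$. Now reduce mod $\mathfrak p$, and set
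$$m=np+2j+1,\qquad g(t)=(t-\lambda)^m\prod_{\mu\neq\lambda}(t-\mu)^{r(n+1)p}.$$
For large $p$, the degree of $g$ is at most $p^2$. By (2.2.2), $g(\nabla)$ annihilates the other summands. On the $\lambda$-summand, $\nabla-\lambda$ takes a leading term $q^aw$ to $q^{a-1}(B+a)w$, and $\nabla-\mu$ multiplies it by $\lambda-\mu$. Consequently, for some constant $\kappa\neq0$,
$$\Phi^{-1}g(\nabla)x=\kappa\,q^{j-m}\prod_{i=0}^{m-1}(B+j-i)\,y+O(q^{j-m-1}).$$
In particular, $g(\nabla)x=O(q^{2j-m})=O(q^{-np-1})$. By Lemma 2.2.1 it vanishes, so the product annihilates every $y$. Any $p$ consecutive factors multiply to $B^p-B$. Hence
$$(B^p-B)^n\prod_{|i|\le j}(B-i)=0\quad\text{modulo almost all }\mathfrak p. \tag{2.2.3}$$

All roots of the polynomial in (2.2.3) lie in $\mathbb F_p$. By Kronecker's theorem the eigenvalues of $B$ are rational, which completes the proof of Theorem 1.2.1.

For $p>2j$, the roots $-j,\dots,j$ have multiplicity $n+1$, and all other roots have multiplicity $n$. A non-integer eigenvalue of $B$ is not congruent to any of $-j,\dots,j$ once $p$ is large. Since $B$ is in Jordan form over $\mathcal O$, its blocks keep their sizes mod $\mathfrak p$. This proves Theorem 1.2.2. ∎

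## 3. Two-pointed stable maps

This section proves Theorem 1.2.3. After the preliminaries, Section 3.2 constructs $R$ with rational coefficients, and Section 3.3 bounds its denominators.

### 3.1. Preliminaries

**(3.1a) The spine.** Fix a compatible almost complex structure. For $d\geq1$, let $\overline{\mathcal M}_d$ be the compact space of genus zero stable maps $\xi=(C,z_-,z_+,f)$ with two marked points and Chern number $d$.

The *spine* of $C$ is the chain of components $C_1,\dots,C_l$ leading from $z_-$ to $z_+$. The other components form trees attached to the spine. The *weight* $d_i$ is the total Chern number of $C_i$ and the trees attached to it, so that $\sum d_i=d$. By monotonicity, every nonconstant component has positive Chern number. Together with stability, this gives $d_i\geq1$.

The *entry point* of a component is its special point nearest to $z_-$. For $C_1$, this is $z_-$ itself.

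**(3.1b) The virtual class.** We use global Kuranishi charts [AMS1, HS, AMS2]. Such a chart presents $\overline{\mathcal M}_d$ as the zero set of a section $s$ of an oriented vector bundle $E$ over an oriented, locally linear, topological orbifold $X$. Integration over the virtual class means integration over $X$ against $s^*\tau_E$, where $\tau_E$ is the Thom class. We may shrink $X$ around $s^{-1}(0)$. The following standard properties are all that we need.

- **Local structure.** The universal curve and map extend to $\pi:\mathcal C\to X$ and $f:\mathcal C\to M$. The classifying map from $X$ to the smooth stack of two-pointed nodal curves is a topological submersion. Near $\xi\in\overline{\mathcal M}_d$, the orbifold is $T_\xi/\mathrm{Aut}(\xi)$, where as virtual real representations
$$T_\xi-E_\xi=\mathrm{ind}(D_f)+\mathrm{def}(C,z_\pm)-\mathrm{aut}(C,z_\pm). \tag{3.1.1}$$
Here $D_f$ is the linearized Cauchy–Riemann operator. The last two terms are the infinitesimal deformations and automorphisms of the pointed domain.

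- **Splitting.** For $0<a<d$, let $\Delta_a\subset X$ be the locus where a node separates $z_-$ from $z_+$, with Chern number $a$ on the side of $z_-$. The restriction of the chart to $\Delta_a$ has zero set $\overline{\mathcal M}_a\times_M\overline{\mathcal M}_{d-a}$. Its virtual class is the product of those of the two factors, intersected with the diagonal of $M$.

- **Divisor.** Let $\mathrm{ev}_\pm$ be evaluation at $z_\pm$. For an even class $F\in H^*(X;\mathbb Q)$, define an endomorphism $\langle F\rangle_d$ of $H\otimes\mathbb Q$ by
$$\int_My\cdot\langle F\rangle_d\,x=\int_{[\overline{\mathcal M}_d]^{\mathrm{vir}}}F\cdot\mathrm{ev}_-^*y\cdot\mathrm{ev}_+^*x.$$
Then $A_d=d\,\langle1\rangle_d$.

The first property is part of the construction of the charts. The second is the geometric statement underlying the splitting axiom, and the third is the divisor axiom; see [H, Section 3] and [AMS2]. Agreement with the classical definition of the quantum product is proved in [H, Section 6].

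The virtual dimension is $2(n+d-1)$. Hence, if $F$ has degree $2k$, then $\langle F\rangle_d$ has degree $2(k+1-d)$.

**(3.1c) Tautological line bundles.** After shrinking $X$, all curves in our family have positive weights. The node in the definition of $\Delta_a$ is then unique. So $\Delta_a$ is a smooth divisor, whose normal bundle is the tensor product of the two tangent lines at that node. Define
$$L_1=T^*_{z_-}C,\qquad L_{a+1}=L_a\otimes\mathcal O(-\Delta_a),\qquad \psi_a=c_1(L_a).$$

**Lemma 3.1.1.** *(i) For $0\le k<d$,*
$$\mathrm{ev}_+^*c_1-\mathrm{ev}_-^*c_1=d\,\psi_{k+1}+\sum_{0<a\le k}a\,[\Delta_a]-\sum_{k<a<d}(d-a)[\Delta_a]. \tag{3.1.2}$$

*(ii) On $\overline{\mathcal M}_a\times_M\overline{\mathcal M}_{d-a}$, the bundles $L_1,\dots,L_d$ restrict to the $L_1,\dots,L_a$ of the first factor, followed by the $L_1,\dots,L_{d-a}$ of the second.*

*(iii) If $d_1+\cdots+d_{i-1}<a\le d_1+\cdots+d_i$, then the fibre of $L_a$ at $\xi$ is the cotangent line of $C_i$ at its entry point, as a representation of $\mathrm{Aut}(\xi)$.*

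*Proof.* Let $\mathcal C_a\subset\pi^{-1}(\Delta_a)$ be the part lying on the $z_+$ side of the node. The line bundle $\mathcal O(z_+-z_-+\sum_a\mathcal C_a)$ has degree zero on every component of every fibre. Since the fibres have genus zero, it is pulled back from $X$. Restriction to $z_-$ identifies it:
$$\mathcal O\Big(z_+-z_-+\sum_a\mathcal C_a\Big)\cong\pi^*L_1. \tag{3.1.3}$$
Multiply the Chern classes of both sides by $f^*c_1$, and integrate over the fibres. The result is the relation from [LP],
$$\mathrm{ev}_+^*c_1-\mathrm{ev}_-^*c_1+\sum_a(d-a)[\Delta_a]=d\,\psi_1.$$
Substituting $\psi_1=\psi_{k+1}+\sum_{a\le k}[\Delta_a]$ gives (i).

Restricting (3.1.3) to $z_+$ shows that $L_d\cong T_{z_+}C$. In (ii), each $\mathcal O(\Delta_b)$ with $b\ne a$ restricts to the corresponding bundle on one of the factors. This proves the claim for $L_1,\dots,L_a$. In particular, $L_a$ is the tangent line of the first branch at the node. Then $L_{a+1}$ is the cotangent line of the second branch, and the rest of (ii) follows. Part (iii) follows from (ii), because $\mathcal O(\Delta_a)$ is trivial away from $\Delta_a$. ∎

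### 3.2. The gauge transformation

Write $P_k=\psi_1\cdots\psi_k$, with $P_0=1$. Define $R=\sum R_dq^d$ and $N=\sum N_dq^d$ by $R_0=1$, $N_0=A_0$, and
$$R_d=\sum_{k=0}^{d-1}\langle P_k\rangle_d,\qquad N_d=d\,\langle P_d\rangle_d\qquad(d\geq1). \tag{3.2.1}$$
Every $N_d$ has degree $2$.

**Proposition 3.2.1.** *These series satisfy (1.2.1).*

*Proof.* By splitting and Lemma 3.1.1(ii),
$$\langle P_k\,[\Delta_a]\rangle_d=\begin{cases}\langle P_a\rangle_a\,\langle P_{k-a}\rangle_{d-a}&a\le k,\\ \langle P_k\rangle_a\,\langle1\rangle_{d-a}&a>k.\end{cases}$$
Multiplying (3.1.2) by $P_k$ therefore yields
$$\langle P_k\rangle_dA_0-A_0\langle P_k\rangle_d=d\,\langle P_{k+1}\rangle_d+\sum_{0<a\le k}N_a\langle P_{k-a}\rangle_{d-a}-\sum_{k<a<d}\langle P_k\rangle_aA_{d-a}.$$
Summing over $0\le k<d$ gives
$$R_dA_0-A_0R_d=(dR_d-A_d+N_d)+\sum_{0<a<d}N_aR_{d-a}-\sum_{0<a<d}R_aA_{d-a}.$$
This is the $q^d$ coefficient of $q\partial_qR+NR=RA$, which is equivalent to (1.2.1). ∎

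### 3.3. Integrality

**(3.3a) General position.** Denominators in a virtual count come from isotropy groups. They disappear if the fixed loci have too small a virtual dimension.

**Lemma 3.3.1.** *Let $V$ be an oriented vector bundle over an oriented orbifold $X$, and $s$ a section with compact zero set. Put $j=\dim X-\mathrm{rank}\,V$. Suppose that*
$$\dim T_\xi^G-\dim V_\xi^G<j$$
*for every $\xi\in s^{-1}(0)$ and every nontrivial subgroup $G$ of its isotropy group. Then, for any map $h:X\to Y$ to a closed smooth manifold and any $\gamma\in H^j(Y;\mathbb Z)$, the number $\int_Xs^*\tau_V\cdot h^*\gamma$ is an integer.*

*Proof.* Work on a small compact neighbourhood of $s^{-1}(0)$, where the inequality holds at all points. Let $Z$ be the codimension $j$ skeleton of a smooth triangulation of $Y$. Then $\gamma$ lifts to $H^j(Y,Y\setminus Z;\mathbb Z)$.

The locus of nontrivial isotropy is a countable union of small compact sets $K$, each lying in the fixed subspace $T^G$ of a linear chart $T/G$ with $G\neq1$. Over $K$, any section takes values in $V^G$. By the dimension assumption, an arbitrarily $C^0$-small perturbation of $(s,h):K\to V^G\times Y$ misses $\{0\}\times Z$. Such a perturbation extends to $X$, by using the invariant projection $T\to T^G$ and a cutoff function. Missing $\{0\}\times Z$ over $K$ is thus an open and dense condition. By Baire's theorem, a small perturbation achieves it for all $K$ at once.

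This does not change the integral. The integrand is now an integral class, supported on a compact subset of the oriented manifold where the isotropy is trivial. ∎

**(3.3b) Fixed loci.** Fix $\xi\in\overline{\mathcal M}_d$ and a nontrivial subgroup $G\subset\mathrm{Aut}(\xi)$. The stabilizer of a component fixes its entry point, so it acts on that component through a cyclic group of rotations. Call the component *rotating* if this cyclic group is nontrivial. It then has exactly one other fixed point, which we call its *tip*.

Each $C_i$ is preserved by $G$. Let $m_i$ be the order of its rotation group. If $m_i>1$, the tip of $C_i$ is the special point leading to $z_+$, so trees are attached only along orbits of size $m_i$.

No element of $G$ exchanges the branches of a node. Hence $\bar C=C/G$ is again a two-pointed nodal curve of genus zero. Let $\bar d$ be the Chern number of the induced map $\bar f:\bar C\to M$.

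**Lemma 3.3.2.** *(i) Each $m_i$ divides $d_i$, and $\bar d\le\sum_id_i/m_i$. Moreover, $\bar d<d$.*

*(ii) We have $\dim T_\xi^G-\dim E_\xi^G\le2(n+\bar d-1)$, with strict inequality unless all the $m_i$ are equal.*

*Proof.* (i) A component of $\bar C$ with Chern number $e\geq0$ contributes $e$ to $\bar d$, and $oe$ to one of the $d_i$, where $o$ is the size of a generic orbit above it. Collapsing the trees maps that orbit equivariantly onto an orbit of size $m_i$ in $C_i$. So $m_i$ divides $o$, which gives the first two claims.

If $\bar d=d$, then $G$ fixes all nonconstant components pointwise. Every leaf of the dual tree is nonconstant or carries a marked point. Hence $G$ preserves all leaves, and therefore all components and nodes. Since constant components have at least three special points, $G$ is trivial, contrary to assumption.

(ii) We take invariants in (3.1.1). The equivariant index of $D_f$ can be computed from a holomorphic structure on $f^*TM$ pulled back from $\bar C$. Its invariant part is the Euler characteristic of $\bar f^*TM$, so it has complex dimension $n+\bar d$.

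As a virtual representation, $\mathrm{def}-\mathrm{aut}$ is a sum over nodes and components. A node contributes the tensor product of its two tangent lines. A component contributes the tangent lines at its special points, minus its three-dimensional space of vector fields. Call a node *balanced* if its stabilizer acts trivially on its contribution. The complex dimensions of the invariant parts are as follows.

- An orbit of nodes contributes $1$ if it is balanced, and $0$ otherwise.
- An orbit of components, whose image in $\bar C$ has $u$ special points, contributes $u-3$. The exception is a rotating component whose tip is not special, which contributes $u-2$. Indeed, on a rotating component there is one invariant vector field, and the tangent lines at the two fixed points contribute nothing.

On any two-pointed tree, the number of nodes plus $\sum(u-3)$ equals $-1$. Therefore
$$\dim_{\mathbb C}(\mathrm{def}-\mathrm{aut})^G=-1+b-\nu,$$
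where $b$ counts the orbits of exceptional components, and $\nu$ the orbits of unbalanced nodes.

An exceptional component is rotating and lies off the spine. If the entry node of a rotating component off the spine is balanced, then the preceding component is also rotating, and has that node as its tip. In particular, it too lies off the spine. Moving towards the spine from an exceptional component, we must therefore meet a first unbalanced node, and that node does not separate $z_-$ from $z_+$. The original component is recovered from the node by following tips outwards. This defines an equivariant injection, so $b\le\nu$.

Finally, if $m_i\neq m_{i+1}$, then the node between $C_i$ and $C_{i+1}$ is unbalanced. It is not in the image of our injection, so $b<\nu$. ∎

**(3.3c) The factorial.**

**Proposition 3.3.3.** *For $0\le k<d$, the endomorphism $(k+1)!\,\langle P_k\rangle_d$ preserves $H$.*

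*Proof.* The bundle $W=\bigoplus_{a=1}^kL_a^{\otimes(a+1)}$ has Euler class $(k+1)!\,P_k$. We apply Lemma 3.3.1 to $V=E\oplus W$, with the section $(s,0)$ and the map $h=(\mathrm{ev}_-,\mathrm{ev}_+)$. Here $j=2(n+d-1-k)$. Since the Poincaré pairing on $H$ is unimodular, it is enough to check the hypothesis of that lemma.

Fix $\xi$ and $G$ as in (3.3b). Call $a\in\{1,\dots,d\}$ *moving* if $G$ acts nontrivially on the fibre of $L_a^{\otimes(a+1)}$. By Lemma 3.1.1(iii), there are $d_i$ consecutive indices belonging to $C_i$, and such an index is moving exactly when $m_i\nmid a+1$. Since $m_i$ divides $d_i$, the total number of moving indices is
$$\sum_i(d_i-d_i/m_i)\le d-\bar d.$$
Let $\beta$ be the number of moving indices $a\le k$. Then $\dim W_\xi^G=2(k-\beta)$, and Lemma 3.3.2(ii) gives
$$\dim T_\xi^G-\dim V_\xi^G\;\le\;2(n+\bar d-1-k+\beta)\;\le\;j.$$
One of the two inequalities is always strict.

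- If the $m_i$ are not all equal, the first is strict by Lemma 3.3.2(ii).
- If they all equal $m>1$, then $m$ divides $d$, so the index $d$ is moving. As $k<d$, that index is not counted in $\beta$, and the second inequality is strict.
- If they all equal $1$, then $\beta=0$ and $\bar d<d$, so the second is again strict. ∎

*Proof of Theorem 1.2.3.* Take $R$ and $N$ from (3.2.1). They satisfy (1.2.1) by Proposition 3.2.1. For $k<d$, the number $(k+1)!$ divides $d!$. Hence Proposition 3.3.3 shows that $d!\,R_d$ is integral, which means that $R$ has entries in $\Gamma$. ∎
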